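\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{On the Norms of Algebraic Radon-like Transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^p\to L^r$ norm of an arbitrary algebraic Radon-like transform over
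$\F_q$ is determined up to a bounded factor, once $\F_q$ contains a suitable
fixed field. There is no restriction on dimension, codimension, curvature or
exponents, and endpoints are included. Indicator functions of subvarieties
attain the norm to this accuracy. The same is true for every Brascamp--Lieb form
built from polynomial maps. We deduce a criterion for estimates over the local
fields $\F_q((\tau))$, and show that estimates over $\C$ imply their
analogues over finite fields.
\end{abstract}

\maketitle

\section{Introduction}

Two maps $\pi_1:Z\to X$ and $\pi_2:Z\to Y$ between measure spaces define a
Radon-like transform $T$, through the formula
\[
\langle Tf,g\rangle=\int_Z (f\circ\pi_1)\,(g\circ\pi_2).
\]
Three questions come first in the study of such an operator.
\begin{enumerate}
\item For which exponents does $T$ map $L^p(X)$ to $L^r(Y)$?
\item How large is its norm?
\item Is the norm attained, up to a constant factor, by indicator functions
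of geometrically simple sets?
\end{enumerate}
Functions which attain the norm up to a constant factor are called
quasiextremals.

The model case is convolution with affine surface measure on the paraboloid in
$\R^d$, acting from $L^{(d+1)/d}$ to $L^{d+1}$. Christ related its
quasiextremals to a family of sets called paraballs \cite{Ch1}, used this to prove
that extremals exist \cite{Ch2}, and then identified them \cite{Ch3}. The paper
\cite{Ch2} ends by asking for a theory of other hypersurfaces. When both
maps have one-dimensional fibers, Tao and Wright \cite{TW} answered question (1)
up to endpoints, with two-parameter Carnot--Carath\'eodory balls in place
of paraballs. For fibers of general dimension, Gressman's testing conditions
\cite{Gr2} give an answer on one scaling line. We know of no criterion that
covers all transforms and all exponents.

Carbery, Stones and Wright \cite{CSW} posed the corresponding problem for
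averages over varieties in $\F_q^d$, where one seeks bounds independent of $q$.
They solved it for varieties with the best possible Fourier decay. Further
special varieties, such as quadratic cones, have since been treated by means
of exponential sums; see for instance \cite{KS}.

This paper answers the three questions over finite fields, for all algebraic
Radon-like transforms and their multilinear analogues. Each subvariety of $Z$
gives an evident lower bound for the norm, and we prove that the largest of
these is also an upper bound. The constant grows slowly enough with the
dimension that the theorem applies to spaces of jets. This yields a criterion,
with an arbitrarily small power loss, over local function fields with large
residue field.

We do not settle the problem for Lebesgue measure on $\R^d$. Nor do we find
exact constants, or describe all quasiextremals.

\section{Results}

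Let $K$ be an algebraically closed field.

\begin{definition}
A \emph{datum} consists of a nonempty Zariski locally closed set
$Z\subset K^N$, polynomial maps $\pi_j:K^N\to K^{n_j}$ of degree at most
$\Delta$, and exponents $c_j\ge0$, for $1\le j\le m$.

A \emph{subvariety of $Z$} is an irreducible closed subset of $\overline Z$
which meets $Z$. Its degree is unrestricted. For a subvariety $V$, we write
$\pi_j(V)$ for the Zariski closure of its image. Set
\begin{equation}\label{eq:kappa}
\kappa=\max_V\Big(\dim V-\sum_{j=1}^m c_j\dim\pi_j(V)\Big).
\end{equation}
\end{definition}

Points are subvarieties, so $\kappa\ge0$. We write $\deg Z$ for the sum of
the degrees of the irreducible components of $\overline Z$.

\begin{theorem}\label{thm:main}
\noindent(i)
Let $\Lambda\subset K$ be any set with $q$ elements, $1\le q<\infty$. For all
finitely supported $f_j:K^{n_j}\to[0,\infty)$,
\begin{equation}\label{eq:main}
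\sum_{z\in Z\cap\Lambda^N}\ \prod_{j=1}^m f_j(\pi_jz)^{c_j}
\le C\,q^{\kappa}\prod_{j=1}^m\Big(\sum_x f_j(x)\Big)^{c_j},
\end{equation}
where
\begin{equation}\label{eq:constant}
C=(1+m\Delta)^{\dim Z}\,\deg Z\,\prod_{j=1}^m(24h_j)^{c_jn_j},
\qquad h_j=\min(n_j,\log_2 2q).
\end{equation}
In particular, $C$ is bounded independently of $q$, of $K$, and of the
coefficients of the maps.

\noindent(ii)
Let $K$ be the algebraic closure of a finite field. Let $\bA(q)$ be the
smallest number which can replace $Cq^\kappa$ in \eqref{eq:main} when
$\Lambda=\F_q$. There is a subfield $\F_{q_0}$, independent of the exponents,
such that
\[
(1-o(1))\,q^\kappa\le\bA(q)\le C\,q^\kappa
\]
as $q\to\infty$ through powers of $q_0$. The lower bound is realized by the
indicator functions of the sets $\pi_j(V)\cap\F_q^{n_j}$, for a subvariety $V$
which does not depend on $q$.

\noindent(iii)
If $\dim V\le\sum_jc_j\dim\pi_j(V)$ for every subvariety, then \eqref{eq:main}
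holds with the sum extended over all of $Z$, with $h_j=n_j$, and without the
factor $q^\kappa$.
\end{theorem}

Now let $X,Y$ be affine varieties over a finite field, and let $\pi_1:Z\to X$
and $\pi_2:Z\to Y$ be polynomial maps, everything being defined over that field.
Give each $\F_q$-point of $X$ the mass $q^{-\dim X}$, and do likewise for $Y$
and $Z$. Let $T_q$ be the resulting Radon-like transform.

\begin{corollary}\label{cor:radon}
For $1\le p,r\le\infty$ put
\[
\lambda=\max_V\Big(\frac{\codim_X\pi_1(V)}{p}+\frac{\codim_Y\pi_2(V)}{r'}
-\codim_ZV\Big).
\]
Then $\|T_q\|_{L^p\to L^r}\le Cq^\lambda$ over every finite extension of the ground
field, and $\|T_q\|_{L^p\to L^r}\ge(1-o(1))q^\lambda$ along the powers of some $q_0$.
Hence the set of $(1/p,1/r)$ for which the $T_q$ are uniformly bounded is the closed
convex polygon $\{\lambda\le0\}$. Its vertices are rational.
\end{corollary}

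The tangent spaces of a subvariety are closed under brackets, so curvature
restricts the possible dimensions. Here is one consequence. Let
$\Phi:K^k\to K^{d-k}$ be a polynomial map of degree at most $\Delta$ with
coefficients in $\F_q$, where $K=\overline{\F}_q$. Let $U\subset K^k$ be
nonempty and Zariski open, and define
\begin{equation}\label{eq:conv}
T_qf(y)=q^{-k}\sum_{t\in U\cap\F_q^k}f\big(y-(t,\Phi(t))\big).
\end{equation}
For subspaces $A,B\subset K^k$, let $\Phi''_t(A,B)\subset K^{d-k}$ be the span of
the vectors $\sum_{i,j}v_iw_j\,\partial_i\partial_j\Phi(t)$ with $v\in A$,
$w\in B$.

\begin{theorem}\label{thm:curv}
Let $1\le p\le r\le\infty$. Suppose that
\begin{equation}\label{eq:curv}
\Big(\frac1p-\frac1r\Big)\codim\Phi''_t(A,B)
\le\frac{\codim A}{r}+\frac{\codim B}{p'}
\end{equation}
for all $t\in U$ and all subspaces $A,B\subset K^k$. Then the norm of
\eqref{eq:conv} from $L^p$ to $L^r$ is bounded in terms of $d$ and $\Delta$ alone.
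If $\Phi$ is homogeneous quadratic and $U=K^k$, then \eqref{eq:curv} is also
necessary for a bound which is uniform over all finite extensions of $\F_q$.
\end{theorem}

A finite field has only one scale. For a setting with many scales, let
$\cO_q=\F_q[[\tau]]$, with Haar probability measure. Fix polynomial maps $\pi_j$
in $N$ variables, with $n_j$ components and with coefficients in $\cO_{q_1}$, and let
$q$ range over powers of $q_1$. Let $\bB(q,L)$ be the best constant in
\[
\int_{\cO_q^N}\prod_j(f_j\circ\pi_j)^{c_j}
\le\bB(q,L)\prod_j\Big(\int_{\cO_q^{n_j}}f_j\Big)^{c_j}
\]
for functions $f_j\ge0$ which are constant on cosets modulo $\tau^L$, that is, on balls of radius
$\delta=q^{-L}$. Reduction modulo $\tau^L$ turns $\pi_j$ into a polynomial map
of jets, $\pi_j^L:K^{NL}\to K^{n_jL}$, where $K=\overline{\F}_{q_1}$.

\begin{theorem}\label{thm:local}
The following are equivalent.

\noindent(a) For every $\eps>0$ and all sufficiently large $q$, the bound
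$\bB(q,L)\le\delta^{-\eps}$ holds for all $L\ge1$.

\noindent(b) For every $L\ge1$ and every subvariety $V\subset K^{NL}$,
\[
\codim V\ge\sum_jc_j\codim\pi_j^L(V).
\]
\end{theorem}

Our last result concerns the passage from Euclidean space to finite fields.

\begin{theorem}\label{thm:transfer}
Let the polynomial $H\neq0$ and the maps $\pi_j$ have integer coefficients.
Suppose that for each compact $\Omega\subset\{z\in\C^N:H(z)\ne0\}$,
\begin{equation}\label{eq:complex}
\Big|\Omega\cap\bigcap_j\pi_j^{-1}(E_j)\Big|\le C_\Omega\prod_j|E_j|^{c_j}
\end{equation}
for all bounded open $E_j\subset\C^{n_j}$, where $|\cdot|$ is Lebesgue measure.
Then for all finite fields of sufficiently large characteristic and all
$f_j\ge0$,
\[
q^{-N}\sum_{\substack{z\in\F_q^N\\H(z)\ne0}}\prod_jf_j(\pi_jz)^{c_j}
\le C\prod_j\Big(q^{-n_j}\sum_{x\in\F_q^{n_j}}f_j(x)\Big)^{c_j},
\]
with $C$ independent of the field.
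\end{theorem}

\begin{remark}
The field extension in Theorem~\ref{thm:main}(ii) cannot be dispensed with.
The curve $x^2+y^2=0$, for instance, has only one point over $\F_q$ when
$q\equiv3\pmod4$.
\end{remark}

For linear maps, the criterion with subspaces in place of subvarieties is due to
Bennett, Carbery, Christ and Tao \cite{BCCT}; see also \cite{CDKSY}. The nonlinear
Brascamp--Lieb inequalities of \cite{Zh1,BBBCF,Du} impose conditions on the
linearized maps at each point. Such conditions do not detect curvature. For the
parabola in odd characteristic, $\dim Z=3$, and the exponents $c_1=c_2=2/3$ give
$\kappa=1/3$. The plane spanned by the kernels of $d\pi_1$ and $d\pi_2$ would give
$2/3$, but no surface is everywhere tangent to these planes.

The proof is an instance of the polynomial method with multiplicities \cite{DKSS}.
Its main step, Proposition~\ref{prop:factor}, is an algebraic counterpart of
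Guth's visibility lemma \cite{Gu}. Orders of vanishing were balanced among many
points in work on joints \cite{Zh2,TYZ}, and a related factorization appears in
\cite{CT}. For a single point, the numbers in that proposition are close to the
successive minima of Ambro and Ito \cite{AI}. The use of derivatives to control
base loci is familiar from \cite{EKL}.

In what follows, a factor with $c_j=0$ is understood to equal $1$. Such factors
may be deleted, so we assume that every $c_j$ is positive.

\section{Preliminaries}

The facts recalled here hold in every characteristic.

\subsection{Orders of vanishing}

The Hasse derivatives of a polynomial $Q$ are defined by
$Q(x+y)=\sum_\alpha\partial^{(\alpha)}Q(x)\,y^\alpha$. Thus
$\partial^{(\alpha)}y^\beta=\binom\beta\alpha y^{\beta-\alpha}$. The order
$\ord_xQ$ is the least $|\alpha|$ for which $\partial^{(\alpha)}Q(x)\ne0$, with
$\ord_x0=\infty$. It is additive under products and invariant under affine changes of
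coordinates. Moreover
\begin{equation}\label{eq:ord}
\ord_x\partial^{(\alpha)}Q\ge\ord_xQ-|\alpha|,
\qquad
\ord_z(Q\circ\pi)\ge\ord_{\pi z}Q
\end{equation}
for any polynomial map $\pi$.

The initial form of $Q\neq0$ at $x$ is the lowest nonzero homogeneous term of its
Taylor expansion there. If $W\ni x$ is an irreducible variety, its tangent cone at
$x$ is the common zero set of the initial forms of the polynomials vanishing on
$W$. This cone has the same dimension as $W$.

\subsection{Cutting by a hypersurface}

For an irreducible variety $V\subset K^N$, let $e_z(V)$ be its Hilbert--Samuel
multiplicity at $z$. This is a positive integer if $z\in V$, and we set it equal
to $0$ otherwise. If $V=\{z\}$, then $e_z(V)=\deg V=1$.

\begin{lemma}\label{lem:bezout}
Let $V$ be irreducible of dimension $k\ge1$, and let $P$ be a polynomial which does not vanish
identically on $V$. The irreducible components $V'$ of $V\cap\{P=0\}$ have dimension
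$k-1$, and carry positive integer multiplicities $\iota(V')$ such that
\begin{gather}
\sum_{V'}\iota(V')\deg V'\le\deg P\cdot\deg V,\label{eq:deg}\\
\sum_{V'}\iota(V')\,e_z(V')\ge\ord_zP\cdot e_z(V)
\quad\text{for every }z.\label{eq:mult}
\end{gather}
\end{lemma}

Here $\iota(V')$ is the length of the local ring of $V$ along $V'$, modulo $P$.
Inequality \eqref{eq:deg} is B\'ezout's theorem \cite[Theorem~I.7.7]{Ha}, with the
components at infinity discarded. For $z\in V$ with $P(z)=0$, the left side of
\eqref{eq:mult} is the multiplicity of $\cO_{V,z}/(P)$, by
\cite[Theorem~14.7]{Ma}. The inequality is then \cite[Theorem~14.9]{Ma}.

\subsection{Counting points}

Let $V$ be an irreducible variety over $\overline{\F}_{q_0}$ which is defined over
$\F_{q_0}$. By the theorem of Lang and Weil \cite{LW}, it has
$(1+o(1))q^{\dim V}$ points over $\F_q$, as $q\to\infty$ through powers of $q_0$.
A fixed proper closed subset of $V$ has $O(q^{\dim V-1})$ such points.

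\section{Step 1: Forms which vanish along cones}

We first bound the dimension of a space of forms having high order along cones
of each dimension. The cones need not be linear or nested.

\begin{lemma}\label{lem:forms}
Let $\mathcal H$ be a vector space of homogeneous polynomials of degree $\nu$ on $K^n$.
For $1\le i\le n$, let $a_i\ge0$ and let $\Gamma_i$ be an irreducible closed cone
of dimension at least $i$. Suppose that
\[
\ord_vQ\ge\nu-a_i\qquad\text{for all }Q\in\mathcal H,\ v\in\Gamma_i,\ 1\le i\le n.
\]
Then $\dim\mathcal H$ is at most the number of $(n-1)$-tuples of nonnegative integers with
\begin{equation}\label{eq:partial}
\beta_1+\dots+\beta_i\le a_i\qquad(1\le i\le n-1).
\end{equation}
\end{lemma}

\begin{proof}
We choose coordinates $y_1,\dots,y_n$ one at a time. Put $\Gamma_i^0=\Gamma_i$.
Suppose that for each $i\ge s$ we have an irreducible cone $\Gamma_i^{s-1}$, of
dimension at least $i-s+1$, on which $y_1,\dots,y_{s-1}$ vanish. Since $K$ is
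infinite, some linear form $y_s$ vanishes identically on none of these cones. It is
necessarily independent of $y_1,\dots,y_{s-1}$. Let $\Gamma_i^s$ be a component of
$\Gamma_i^{s-1}\cap\{y_s=0\}$. It is a nonempty cone of dimension at least $i-s$.

By the least exponent of a nonzero form we mean the lexicographically least
$\beta$ for which $y^\beta$ occurs in it. We claim that a form $P$ with least exponent
$(\beta_1,\dots,\beta_i,0,\dots,0)$ cannot vanish identically on $\Gamma_i$.

Suppose that it does. Then $y_1^{\beta_1}$ divides $P$, and the quotient still
vanishes on $\Gamma_i^0$, by irreducibility. Setting $y_1=0$ in the quotient gives a
nonzero form which has least exponent $(0,\beta_2,\dots,\beta_i,0,\dots,0)$ and
vanishes on $\Gamma_i^1$. After $i$ such operations we have a nonzero form of degree
zero which vanishes on $\Gamma_i^i$. This is absurd.

Now let $0\ne Q\in\mathcal H$ have least exponent $\beta$, and put
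\[
\alpha=(0,\dots,0,\beta_{i+1},\dots,\beta_n).
\]
Since $\binom\beta\alpha=1$, the form $\partial^{(\alpha)}Q$ has least exponent
$\beta-\alpha$. By the claim, it is nonzero at some point of $\Gamma_i$. Therefore
$|\alpha|\ge\nu-a_i$, which is \eqref{eq:partial}.

By Gaussian elimination, exactly $\dim\mathcal H$ least exponents occur in $\mathcal H$. Each is
determined by its first $n-1$ entries.
\end{proof}

\begin{lemma}\label{lem:count}
Let $D\ge nq$, let $0\le a_i\le D$, and put $\tilde a_i=\max(a_i,D/q)$ and
$h=\min(n,\log_22q)$. The number of solutions of \eqref{eq:partial} is at most
\[
\frac{(4h)^{n-1}}{(n-1)!}\prod_{i=1}^{n-1}\tilde a_i .
\]
\end{lemma}

\begin{proof}
Group the indices $i\le n-1$ according to the integer $s\ge0$ for which
$2^{-s-1}D<\tilde a_i\le2^{-s}D$. At most $h$ groups are nonempty.

Consider a nonempty group with $k_s$ members. The corresponding $\beta_i$ have sum at
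most $M=2^{-s}D$, and $M\ge D/q\ge k_s$. The number of choices for them is therefore
at most
\[
\frac{(M+k_s)^{k_s}}{k_s!}\le\frac1{k_s!}\prod_{i\text{ in the group}}4\tilde a_i.
\]
Finally, $(n-1)!/\prod_sk_s!\le h^{n-1}$ by the multinomial theorem.
\end{proof}

\section{Step 2: Factorization of a measure}

The next result bounds a probability measure on $K^n$ by a product of $n$
functions. The $i$-th factor is a relative order of vanishing which can be achieved on every
variety of dimension $i$, whatever its degree.

\begin{proposition}\label{prop:factor}
Let $\mu$ be a probability measure on $K^n$ with finite support $E$. Let $q\ge1$ and
$h=\min(n,\log_22q)$. There exist a positive integer $D$ and functions
$0\le\eps_1\le\dots\le\eps_n\le1$ on $E$ with the following properties.

\noindent(a) For every $x\in E$,
\[
\mu(x)\le(24h)^n\prod_{i=1}^n\max\big(\eps_i(x),1/q\big).
\]

\noindent(b) For every irreducible variety $W\subset K^n$ of dimension $i\ge1$, there
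is a polynomial $P$ of degree at most $D$, not vanishing identically on $W$, such that
\[
\ord_xP\ge D\eps_i(x)\qquad\text{for all }x\in E\cap W.
\]
\end{proposition}

\begin{proof}
For $\nu:E\to\{0,1,2,\dots\}$, let $\cL_D(\nu)$ be the space of polynomials of degree
at most $D$ which have order at least $\nu(x)$ at each $x\in E$. Put
\[
G(\nu)=\prod_{x\in E}(\nu(x)+1)^{\mu(x)},\qquad
\gamma(D)=\max\{G(\nu):\cL_D(\nu)\ne0\}.
\]
If $\cL_D(\nu)\ne0$ then $\nu\le D$. Hence $1\le\gamma(D)\le D+1$. It follows that
there is an even $D\ge nq$ with
\[
\gamma(D)\le3\gamma(D/2),
\]
since otherwise $\gamma(2^s)$ would grow at least as fast as a multiple of $3^s$.

Fix such a $D$. Choose $\nu$ to maximize $G(\nu)\dim\cL_D(\nu)$, and write
$\cL=\cL_D(\nu)$. We use maximality twice.

First take $\nu'$ with $G(\nu')=\gamma(D/2)$ and $\cL_{D/2}(\nu')\neq0$. The product of a
nonzero element of this space with any polynomial of degree at most $D/2$ lies in
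$\cL_D(\nu')$. Thus
\[
\gamma(D)\dim\cL\ge G(\nu)\dim\cL\ge\gamma(D/2)\frac{(D/2)^n}{n!},
\]
and so
\begin{equation}\label{eq:large}
\dim\cL\ge\frac{D^n}{3\cdot2^n\,n!}.
\end{equation}

Next, let $\mathcal H_x$ be the space of the homogeneous terms of degree $\nu(x)$ in
the Taylor expansions at $x$ of the elements of $\cL$. Raising $\nu(x)$ by one lowers
$\dim\cL$ by exactly $\dim\mathcal H_x$. By maximality, and since $0<\mu(x)\le1$,
\[
1-\frac{\dim\mathcal H_x}{\dim\cL}
\le\Big(1-\frac1{\nu(x)+2}\Big)^{\mu(x)}\le1-\frac{\mu(x)}{\nu(x)+2}.
\]
With \eqref{eq:large}, this gives
\begin{equation}\label{eq:Hlower}
(\nu(x)+2)\dim\mathcal H_x\ge\frac{\mu(x)D^n}{3\cdot2^n\,n!}.
\end{equation}
In particular, some element of $\cL$ has order exactly $\nu(x)$ at $x$.

For an irreducible variety $W$ define
\[
b(W)=\min\{\ord_wQ:\ w\in W,\ Q\in\cL\}.
\]
For $x\in E$ and $1\le i\le n$ put
\[
a_i(x)=\nu(x)-\max\{b(W):W\ni x,\ \dim W\ge i\},
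\qquad\eps_i(x)=\frac{a_i(x)}D.
\]
We have $b(W)\le\nu(x)$ whenever $x\in W$, and $b(K^n)=0$. Consequently
$0\le a_1(x)\le\dots\le a_n(x)=\nu(x)\le D$.

To prove (b), choose $Q\in\cL$ and $\alpha$ with $|\alpha|=b(W)$, such that
$P=\partial^{(\alpha)}Q$ is nonzero at some point of $W$. For $x\in E\cap W$,
\eqref{eq:ord} gives $\ord_xP\ge\nu(x)-b(W)\ge a_i(x)$.

To prove (a), fix $x$ and take it as the origin. Let $W_i$ attain the maximum in
the definition of $a_i(x)$. Let $\Gamma_i$ be a component of maximal dimension of the
tangent cone to $W_i$ at $x$, so that $\dim\Gamma_i\ge i$.

Let $Q\in\cL$ have the term $Q_0$ in degree $\nu(x)$. If $|\alpha|<b(W_i)$, then
$\partial^{(\alpha)}Q$ vanishes on $W_i$. The form $\partial^{(\alpha)}Q_0$ is either
zero or the initial form of $\partial^{(\alpha)}Q$, so it vanishes on $\Gamma_i$.
Hence every element of $\mathcal H_x$ has order at least $b(W_i)=\nu(x)-a_i(x)$ at every
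point of $\Gamma_i$.

Lemmas~\ref{lem:forms} and~\ref{lem:count} now apply to $\mathcal H_x$. Since
$\nu(x)+2\le3\tilde a_n(x)$, they give
\[
(\nu(x)+2)\dim\mathcal H_x\le\frac{3\,(4h)^{n-1}}{(n-1)!}\,
D^n\prod_{i=1}^n\max\big(\eps_i(x),1/q\big).
\]
Comparison with \eqref{eq:Hlower} proves (a), because
$9n\,2^n(4h)^{n-1}\le(24h)^n$.
\end{proof}

\section{Step 3: Descent through subvarieties}

We now prove Theorem~\ref{thm:main}(i). By homogeneity we may assume that each
$f_j$ is a probability measure. Apply Proposition~\ref{prop:factor} to $f_j$,
obtaining $D_j$ and $\eps_{j,1},\dots,\eps_{j,n_j}$. Put $\eps_{j,0}=0$. Let $S$ be the
set of those $z\in Z\cap\Lambda^N$ at which all the $f_j(\pi_jz)$ are positive.

For a subvariety $V$ and a point $z\in S\cap V$, define
\[
\eta_V(z)=\max\Big(\frac1q,\ \max_j\ \eps_{j,\dim\pi_j(V)}(\pi_jz)\Big).
\]
For $1\le k\le\dim Z$, let $\omega_k(z)$ be the minimum of $\eta_V(z)$ over all
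subvarieties of dimension $k$ which contain $z$. If there are none, put
$\omega_k(z)=1$. Thus $1/q\le\omega_k\le1$.

We bound the product of the $\omega_k$ first from above, on average, and then from
below, pointwise.

\begin{lemma}\label{lem:descent}
Every subvariety $V$ of dimension $k$ satisfies
\[
\sum_{z\in S}e_z(V)\,\omega_1(z)\cdots\omega_k(z)\le(1+m\Delta)^k\deg V.
\]
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ the left side is at most $1$.

Let $k\ge1$. Some coordinate $z_i$ takes infinitely many values on $V$. The polynomial
$P_0=\prod_{a\in\Lambda}(z_i-a)$ then has degree $q$ and vanishes on $S$, but does not
vanish identically on $V$.

For $1\le j\le m$, let $P_j$ be given by Proposition~\ref{prop:factor}(b) with
$W=\pi_j(V)$. If $\pi_j(V)$ is a point, take $P_j=1$. Let $D$ be a common multiple of
$q,D_1,\dots,D_m$, and set
\[
P=P_0^{D/q}\prod_{j=1}^m(P_j\circ\pi_j)^{D/D_j}.
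\]
No factor vanishes identically on the irreducible variety $V$, so neither does $P$.
By \eqref{eq:ord},
\[
\deg P\le(1+m\Delta)D,\qquad
\ord_zP\ge D\eta_V(z)\ge D\omega_k(z)\quad(z\in S\cap V).
\]

Each component $V'$ of $V\cap\{P=0\}$ is either a subvariety of $Z$ of dimension
$k-1$, or disjoint from $S$. By \eqref{eq:mult}, the induction hypothesis, and
\eqref{eq:deg}, in that order,
\begin{align*}
D\sum_{z\in S}e_z(V)\,\omega_1\cdots\omega_k
&\le\sum_{V'}\iota(V')\sum_{z\in S}e_z(V')\,\omega_1\cdots\omega_{k-1}\\
&\le(1+m\Delta)^{k-1}\sum_{V'}\iota(V')\deg V'\\
&\le(1+m\Delta)^kD\deg V.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:pointwise}
For every $z\in S$,
\[
\prod_{k=1}^{\dim Z}\omega_k(z)\ge q^{-\kappa}
\prod_{j=1}^m\prod_{i=1}^{n_j}\max\big(\eps_{j,i}(\pi_jz),1/q\big)^{c_j}.
\]
\end{lemma}

\begin{proof}
We claim that for $1/q<t<1$,
\begin{equation}\label{eq:layers}
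\#\{k:\omega_k(z)<t\}\le\kappa+\sum_jc_j\,\#\{i\ge1:\eps_{j,i}(\pi_jz)<t\}.
\end{equation}
This is clear if the left side is zero. Otherwise let $k$ be the largest index with
$\omega_k(z)<t$, so that the left side is at most $k$. There is a subvariety $V\ni z$
of dimension $k$ with $\eta_V(z)<t$. Since $\eps_{j,i}$ is nondecreasing in $i$, we have
$\eps_{j,i}(\pi_jz)<t$ for $1\le i\le\dim\pi_j(V)$. The definition of $\kappa$ gives
$k\le\kappa+\sum_jc_j\dim\pi_j(V)$, and \eqref{eq:layers} follows.

Integrate \eqref{eq:layers} over $(1/q,1)$ with respect to $dt/t$, and exponentiate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
By Proposition~\ref{prop:factor}(a) and Lemma~\ref{lem:pointwise},
\[
\prod_jf_j(\pi_jz)^{c_j}\le q^\kappa\prod_j(24h_j)^{c_jn_j}
\prod_{k=1}^{\dim Z}\omega_k(z)\qquad(z\in S).
\]
Apply Lemma~\ref{lem:descent} to each component of $\overline Z$. Since
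$\omega_k\le1$, adding the results gives
\[
\sum_{z\in S}\prod_{k=1}^{\dim Z}\omega_k(z)\le(1+m\Delta)^{\dim Z}\deg Z.
\]
Together these prove \eqref{eq:main}, with the constant \eqref{eq:constant}.
\end{proof}

\section{Loose ends}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and (iii)]
Only finitely many vectors
\[
\big(\dim V,\dim\pi_1(V),\dots,\dim\pi_m(V)\big)
\]
occur. Choose one subvariety for each. Choose $q_0$ so that these subvarieties, their images, $Z$ and
the maps are all defined over $\F_{q_0}$.

For any exponents, one of the chosen $V$ attains the maximum in \eqref{eq:kappa}. Let
$f_j$ be the indicator function of $\pi_j(V)\cap\F_q^{n_j}$. Since $V\setminus Z$ is a proper
closed subset of $V$, the Lang--Weil theorem shows that the left side of
\eqref{eq:main} is at least $(1-o(1))q^{\dim V}$. It also shows that
$\sum f_j=(1+o(1))q^{\dim\pi_j(V)}$. This proves (ii).

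Under the hypothesis of (iii), $\kappa=0$. Every finite subset of $Z$ lies in some
$\Lambda^N$, so (iii) follows from (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:radon}]
Take $c_1=1/p$ and $c_2=1/r'$. By positivity and duality,
\[
\|T_q\|_{L^p\to L^r}=q^{c_1\dim X+c_2\dim Y-\dim Z}\,\bA(q).
\]
The exponent displayed here equals $\lambda-\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
If the $\pi_j$ have degree at most $\Delta$, then so do the $\pi_j^L$, for every $L$. Put
\[
\lambda_L=\max_{V\subset K^{NL}}\Big(\sum_jc_j\codim\pi_j^L(V)-\codim V\Big).
\]
For functions which are constant on cosets modulo $\tau^L$, the integrals are averages over
$\F_q^{NL}$ and $\F_q^{n_jL}$. Theorem~\ref{thm:main}(i), with $Z=K^{NL}$ and
$h_j\le\log_22q$, therefore gives
\[
\bB(q,L)\le\Big[(1+m\Delta)^N(24\log_22q)^{\sum_jc_jn_j}\Big]^L\,q^{\lambda_L}.
\]
The bracket does not depend on $L$, and is less than $q^\eps$ for large $q$. Thus (b)
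implies (a).

If (b) fails, fix $L$ with $\lambda_L>0$. By Theorem~\ref{thm:main}(ii), there are
arbitrarily large powers $q$ of $q_1$ with $\bB(q,L)\ge\frac12q^{\lambda_L}$. Hence (a)
fails for $\eps<\lambda_L/L$.
\end{proof}

\section{On curvature and paraballs}

\begin{proof}[Proof of Theorem~\ref{thm:curv}]
The operator \eqref{eq:conv} comes from
\[
Z=K^d\times U,\qquad\pi_1(x,t)=x,\qquad\pi_2(x,t)=x+(t,\Phi(t)).
\]
Here $\deg Z=1$. By Corollary~\ref{cor:radon} and \eqref{eq:constant}, it suffices to
show that $\lambda\le0$.

Write $x=(x',x'')\in K^k\times K^{d-k}$. In the coordinates $(x',x'',t)$, the kernels
of $d\pi_1$ and $d\pi_2$ consist respectively of the vectors
\[
\xi_v=(0,0,v),\qquad\zeta_w=(-w,-\Phi'(t)w,w)\qquad(v,w\in K^k).
\]
They meet only in $0$. The $K^{d-k}$-valued form $\theta=dx''-\Phi'(t)\,dx'$
annihilates both, and
\[
d\theta(\xi_v,\zeta_w)=\sum_{i,j}v_iw_j\,\partial_i\partial_j\Phi(t).
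\]

Let $V$ be a subvariety of codimension $e$. On a dense open subset of $V\cap Z$, the
variety is smooth and both maps $d\pi_i|_{TV}$ have constant rank. Fix a point $(x,t)$
of this subset, and put
\[
A=\{v:\xi_v\in TV\},\qquad B=\{w:\zeta_w\in TV\}.
\]
Let $a,b,u$ be the codimensions of $A$, $B$ and $\Phi''_t(A,B)$.

For $v\in A$ and $w\in B$, extend $\xi_v$ and $\zeta_w$ to local vector fields $\xi$
and $\zeta$ on $V$ which lie in the respective kernels. Their bracket is tangent to
$V$, and $\theta([\xi,\zeta])=-d\theta(\xi,\zeta)$. So the image of $\theta|_{TV}$
contains $\Phi''_t(A,B)$, while its kernel has dimension at least $\dim A+\dim B$.
Since $\dim Z=2k+(d-k)$, we obtain
\[
e\le a+b+u.
\]
The generic rank of a differential is at most the dimension of the image, whence
\[
\codim\pi_1(V)\le e-a,\qquad\codim\pi_2(V)\le e-b.
\]
The contribution of $V$ to $\lambda$ is therefore at most
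\[
\Big(\frac1p-\frac1r\Big)e-\frac ap-\frac b{r'}
\le\Big(\frac1p-\frac1r\Big)u-\frac ar-\frac b{p'}\le0.
\]

Now suppose that $\Phi$ is homogeneous quadratic and $U=K^k$. Given $A$ and $B$,
with $a,b,u$ as above, let
\[
V=\big\{(-w,\ y-\Phi(w),\ v+w):\ v\in A,\ w\in B,\ y\in\Phi''(A,B)\big\}.
\]
Since $\Phi(v+w)-\Phi(v)-\Phi(w)\in\Phi''(A,B)$, its images are
\[
\pi_1(V)=\{(-w,\ y-\Phi(w))\},\qquad\pi_2(V)=\{(v,\ y+\Phi(v))\},
\]
with $v,w,y$ ranging over the same spaces. The codimensions of $V$, $\pi_1(V)$ and
$\pi_2(V)$ are $a+b+u$, $b+u$ and $a+u$. Thus $\lambda\le0$ implies \eqref{eq:curv}.
\end{proof}

For the paraboloid, with $B=A^\perp$, the last two sets are the algebraic form of a
dual pair of paraballs \cite{Ch2}.

\begin{remark}
Take $p=(2d-k)/d$ and $r=p'$, the vertex of the largest triangle of exponents allowed
for a variety of dimension $k$ in \cite{CSW}. Condition \eqref{eq:curv} becomes
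\[
\frac{u}{d-k}\le\frac{a+b}{k}.
\]
For a hypersurface this holds wherever the Hessian of $\Phi$ is nonsingular. Taking
$U$ to be that set gives a uniform $L^{(d+1)/d}\to L^{d+1}$ bound. This answers the
finite field form of the question which closes \cite{Ch2}; for real results see
\cite{Ob,Gr1}.

The condition does not require good Fourier decay. Let $\Phi(t)=(t_it_j)_{i\le j}$,
in odd characteristic. The Fourier transform of the measure has modulus $q^{-1/2}$
at the frequencies dual to $t_1^2$, however large $k$ may be. If
$\alpha=\dim A\ge\beta=\dim B$, then
\[
\dim\Phi''(A,B)\ge\alpha\beta-\binom\beta2\ge\frac{k+1}2(\alpha+\beta-k).
\]
The first inequality counts products of basis vectors in the symmetric square. The
second is linear in $\alpha$, and is immediate for $\alpha=\beta$ and for $\alpha=k$.
Since $d-k=k(k+1)/2$, the condition holds, and this operator is bounded on the full
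triangle.
\end{remark}

\section{Transference from the complex field}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
By Theorem~\ref{thm:main}(i), it is enough to show that
$\kappa\le N-\sum_jc_jn_j$ for $Z=\{H\ne0\}$ over $\overline{\F}_\ell$, for all large
primes $\ell$. Suppose that infinitely many $\ell$ admit a subvariety $V_\ell$ which
violates this inequality.

Choose a smooth point of $V_\ell\cap Z$ at which each $d\pi_j|_{TV_\ell}$ has its
generic rank $s_j$. After passing to an infinite set of primes, we may assume that
$k=\dim V_\ell$ and the $s_j$ do not depend on $\ell$. Since
$s_j\le\dim\pi_j(V_\ell)$,
\begin{equation}\label{eq:violate}
N-k<\sum_jc_j(n_j-s_j).
\end{equation}

Parametrize $V_\ell$ at the chosen point by an $N$-tuple $\varphi$ of formal power series
in $u_1,\dots,u_k$. It has the following properties:
\begin{itemize}
\item $H(\varphi(0))\ne0$, and $\varphi'(0)$ has rank $k$;
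\item $(\pi_j\circ\varphi)'(0)$ has rank $s_j$;
\item all minors of order $s_j+1$ of $(\pi_j\circ\varphi)'$ are zero.
\end{itemize}
These amount to countably many first-order conditions over $\Z$, each involving finitely
many coefficients of $\varphi$. A nonprincipal ultraproduct of the fields
$\overline{\F}_\ell$ is algebraically closed, has characteristic zero, and has the
cardinality of the continuum. It is therefore isomorphic to $\C$. By \L o\'s's theorem, there
is a formal series $\varphi$ over $\C$ with the same properties.

Fix $j$. After a formal change of variables, $s_j$ of the components of
$\pi_j\circ\varphi$ equal $u_1,\dots,u_{s_j}$, up to additive constants. The vanishing
of the minors shows that every component has zero derivative in the other variables.
In characteristic zero, it follows that $\pi_j\circ\varphi=\psi_j\circ\sigma_j$ for formal
maps $\sigma_j$ and $\psi_j$, where $\sigma_j$ has $s_j$ components and $\sigma_j(0)=0$.

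Fix $M\ge1$, and denote truncation at degree $M$ by a superscript $M$. Then
\[
\pi_j(\varphi^M(u))=\psi_j^M(\sigma_j^M(u))+O(|u|^M).
\]
For small $\rho>0$, let $S_\rho$ be the $\rho^M$-neighborhood of
$\varphi^M(\{|u|\le\rho\})$. These sets lie in a fixed compact subset of $\{H\ne0\}$. Since
$\varphi^M$ is an embedding near $0$,
\[
|S_\rho|\gtrsim\rho^{2k+2M(N-k)}.
\]
On the other hand, $\pi_j$ maps $S_\rho$ into the $O(\rho^M)$-neighborhood $E_j$ of the
image under $\psi_j^M$ of a ball of radius $O(\rho)$ in $\C^{s_j}$. Thus
\[
|E_j|\lesssim\rho^{2s_j+2M(n_j-s_j)}.
\]
The implicit constants may depend on $M$, but not on $\rho$.

Insert these bounds into \eqref{eq:complex} and let $\rho\to0$, to obtain
\[
k+M(N-k)\ge\sum_jc_j\big(s_j+M(n_j-s_j)\big).
\]
For large $M$ this contradicts \eqref{eq:violate}.
\end{proof}

The converse is false. Averages over the twisted cubic in $\F_q^3$ are uniformly
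bounded from $L^{5/3}$ to $L^{5/2}$ in large characteristic \cite{CSW}, while over $\R$
or $\C$ the anisotropic dilations force $1/p-1/r\le1/6$. Condition (b) of
Theorem~\ref{thm:local} does detect such dilations, since it can be tested on
jets with prescribed orders of vanishing. We do not know whether the corresponding
condition on complex jets implies estimates over $\C$.

\end{document}
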